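\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ql}{\overline{\mathbb Q}_{\ell}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\pH}{{}^{\mathfrak p}\mathcal{H}}
\newcommand{\pD}{{}^{\mathfrak p}D}
\newcommand{\het}{h_{\text{\rm\'et}}}

\begin{document}

\title{Topological entropy for varieties over an arbitrary field}
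\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Gromov--Yomdin theorem over every algebraically closed field. The entropy of a dominant rational self map is defined as the growth rate of the $\ell$-adic Betti numbers of the iterated refinements of a stratification. For separable maps we show that it is the logarithm of the largest dynamical degree. For a separable endomorphism of a smooth projective variety it is therefore the logarithm of the spectral radius on cohomology, and over $\C$ it is the classical entropy. We also show that every dominant map in characteristic $p$ has a Newton polygon with integral vertices, and that this polygon gives the exact correction to the formula in the inseparable case.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a surjective self map of a smooth complex projective variety $X$. Its topological entropy $h_{\text{top}}(f)$ measures how fast an open cover of $X(\C)$ becomes complicated when it is refined by its preimages under the iterates of $f$ \cite{AKM}. Gromov and Yomdin expressed it through the spectral radius $\rho$ of the action on cohomology.

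\begin{thm}[\cite{Gromov,Yomdin}]\label{GY}
One has $h_{\text{top}}(f)=\log \rho(f^*|H^*(X,\Q))$.
\end{thm}

Now let $k$ be an algebraically closed field of characteristic exponent $p$, so that $p=1$ in characteristic zero, and let $\ell$ be a prime invertible in $k$. Let $X \subseteq \P^N_k$ be a quasi-projective variety of dimension $d \geq 1$. By a \emph{dominant rational self map} we mean a dominant morphism $f \colon U \to X$, where $U \subseteq X$ is a dense open subset. On the closure of the graph of $f$ in $\P^N \times \P^N$, let $H_1$ and $H_2$ be the two hyperplane classes, and put
\[
\delta_j(f)=H_1^{d-j} \cdot H_2^{j}, \qquad \lambda_j(f)=\lim_n \delta_j(f^n)^{1/n}, \qquad \lambda(f)=\max_{0 \leq j \leq d} \lambda_j(f).
\]
The \emph{dynamical degrees} $\lambda_j(f)$ exist and are birational invariants, and the ratios $\mu_j=\lambda_j/\lambda_{j-1}$ satisfy $\mu_1 \geq \dots \geq \mu_d$ \cite{DS,Truong_degrees,Dang}. The right hand side of Theorem \ref{GY} is well understood over $k$, through a series of results which began with the work of Esnault--Srinivas on surfaces \cite{ES}.

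\begin{thm}\label{known}
Let $f$ be a surjective self map of a smooth projective variety over $k$, and fix an embedding $\Q_\ell \hookrightarrow \C$.
\begin{enumerate}
\item (Truong \cite{Truong_Weil}, Shuddhodan \cite{Shu}.) One has $\rho(f^*|H^*(X,\Q_\ell))=\lambda(f)$, and this value is attained on the $f^*$-stable algebra generated by an ample class.
\item (Xie \cite{Xie}.) One has $\rho(f^*|H^{2j})=\lambda_j(f)$ and $\rho(f^*|H^{2j+1}) \leq \sqrt{\lambda_j(f)\lambda_{j+1}(f)}$.
\end{enumerate}
\end{thm}

What is missing over $k$, as pointed out in \cite{Shu}, is the left hand side. Open covers do not supply it. Favre--Truong--Xie \cite{FTX} show that they give entropy zero on Noetherian spaces, and on Berkovich spaces whenever the map has good reduction. Truong \cite{Truong_etale} approaches the question through compactifications of the dynamical system. The categorical entropy of $f^*$ on coherent sheaves \cite{DHKK} gives the expected value over $\C$ \cite{KT}, but it is defined by coherent cohomology and not by the topology of $X$.

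In this article we replace open covers by stratifications, and we weigh each stratum by its Betti numbers. The idea of measuring a dynamical system by the Betti numbers of intersections goes back to Arnold \cite{Arnold}. A \emph{stratification} is a finite partition into locally closed subsets $P_1,P_2,\dots$ which can be numbered so that each $P_1 \cup \dots \cup P_i$ is closed. For a constructible $\Ql$-complex $A$ on $Y$ we write
\[
b(Y,A)=\sum_i \dim H^i_c(Y,A), \qquad b(Y)=b(Y,\Ql).
\]

\begin{defn}\label{def_entropy}
Put $U_0=X$ and $U_{n+1}=f^{-1}(U_n)$, so that $f^n$ is defined on $U_n$. For a stratification $\cP$ of $X$, let $\cP_n$ be the stratification of $U_n$ by the non-empty sets
\[
U_n \cap P_0 \cap f^{-1}P_1 \cap \dots \cap f^{-(n-1)}P_{n-1}, \qquad P_i \in \cP.
\]
The \emph{\'etale entropy} of $f$ is
\[
\het(f)=\sup_{\cP}\ \limsup_n \frac1n \log \sum_{P \in \cP_n} b(P).
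\]
\end{defn}

This definition uses only the \'etale topology, and involves no line bundles, degrees or multiplicities. In characteristic $p$ the intersections counted by $\delta_j(f^n)$ can be far from reduced, so we first determine how their multiplicities grow.

\begin{thm}\label{Newton}
Let $p>1$, and let $f$ be a dominant rational self map of $X$. Let $L^j$ and $L^{d-j}$ be independent generic linear subspaces of $\P^N$ of codimensions $j$ and $d-j$. Then all points of $f^{-n}L^j \cap L^{d-j}$ have the same multiplicity $p^{e_j(f^n)}$, and the limits
\[
\nu_j(f)=\lim_n e_j(f^n)/n
\]
exist. The polygon joining the points $(j,\nu_j)$, $0 \leq j \leq d$, is convex and its vertices are integral. In particular its slopes $s_j=\nu_j-\nu_{j-1}$ are rational numbers with $0 \leq s_1 \leq \dots \leq s_d$.
\end{thm}

We call this the \emph{Newton polygon} of $f$. Its end point is given by $p^{\nu_d}=\deg_i f$, the inseparable degree of $f$. So the polygon is zero exactly when $f$ is separable. In characteristic zero we put $\nu_j=s_j=0$. Our main result is the following.

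\begin{thm}\label{main}
Let $f$ be a dominant rational self map of a quasi-projective variety $X \subseteq \P^N_k$. Then
\begin{equation}\label{formula}
\het(f)=\max_{0 \leq j \leq d} \log \frac{\lambda_j(f)}{p^{\nu_j(f)}}=\sum_{j=1}^d \log^+ \frac{\mu_j}{p^{s_j}}.
\end{equation}
Moreover the following hold.
\begin{enumerate}
\item Let $\cA$ be the stratification of $\P^N$ according to which of the sums $\sum_{i \in J}x_i$, $J \subseteq \{0,\dots,N\}$, vanish. If $\cP$ refines $\cA|_X$, then $\frac1n \log \sum_{P \in \cP_n}b(P)$ converges to $\het(f)$.
\item For all $A,B \in D^b_c(X,\Ql)$,
\[
\limsup_n \frac1n \log b(U_n,A \otimes f^{n*}B) \leq \het(f),
\]
and equality holds for a suitable pair of sheaves.
\item If $k$ is uncountable, one may replace $b(P)$ in Definition \ref{def_entropy} by the number of irreducible components of $P$ without changing $\het(f)$.
\end{enumerate}
\end{thm}

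In particular $\het(f)$ is a birational invariant, is independent of $\ell$, and is unchanged by extension of $k$. Together with Theorem \ref{known} we obtain the analogue of Theorem \ref{GY}.

\begin{cor}\label{GY_k}
Let $f$ be a surjective self map of a smooth projective variety over $k$. If $f$ is separable, for instance an automorphism, then
\[
\het(f)=\log \rho(f^*|H^*(X,\Q_\ell)),
\]
and for $k=\C$ this is $h_{\text{top}}(f)$. For arbitrary $f$ the right hand side equals $\het(f \times \mathrm{id}_X)$.
\end{cor}

Separability is needed in the first assertion, since the Frobenius has entropy zero. In Section \ref{Frobenius} we show that this essentially characterizes the Frobenius among polarized maps.

Theorem \ref{main} also has content over $\C$. The classical entropy of a rational map can be strictly smaller than $\log\lambda(f)$ \cite{Guedj}, whereas $\het(f)$ always equals it. Part (2) gives the optimal exponent in Arnold's problem for algebraic maps: for arbitrary subvarieties $Y$ and $Z$, with no transversality assumption, $b(Y \cap f^{-n}Z)=O((\lambda(f)+\epsilon)^n)$. The same bound holds for the locus of points of period $n$ (Corollary \ref{periodic}). Our arguments neither use nor settle the conjectural extension of Theorem \ref{known} to rational maps \cite{Truong_Weil}.

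The proof builds on Sawin's quantitative sheaf theory \cite{QST}. Applied directly, that theory bounds the growth of Betti numbers by an exponential whose base depends on all the Betti numbers of the linear sections of the graph. We prove a triangular refinement (Proposition \ref{triangular}). Its diagonal terms involve only the \emph{zero dimensional} sections, counted without multiplicity, and a constant independent of $f$. The other terms do not affect the growth rate, and the constant disappears on passing to high iterates. The lower bound has to work over fields such as $\overline{\F}_p$, where generic subspaces are not available. For this we show that the single stratification $\cA$ dominates all generic linear sections (Proposition \ref{test}).

\section{Some preliminaries on inseparable degrees}

Varieties are integral. Throughout, $L^m$ denotes a \emph{generic} linear subspace of codimension $m$ in the projective space at hand. This means that the coefficients of its equations are algebraically independent over the field of definition of all other objects under discussion, including other generic subspaces. We extend scalars to an algebraically closed field containing these coefficients. For a morphism $g \colon Z \to \P^N$ one has $\dim g^{-1}L^m \leq \dim Z-m$, and $g^{-1}L^m$ is empty if $m>\dim Z$.

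\subsection{Summary of results needed on valuated matroids}

Let $K=k(X)$. For $u \in K^d$ define $v(u)$ by
\[
p^{v(u)}=[K:k(u)]_i
\]
if $u$ is a transcendence basis, with $v(u)=0$ in characteristic zero. Otherwise put $v(u)=\infty$. This number is unchanged by algebraically closed extensions of $k$. Since $k$ is perfect, every generating set of a function field over $k$ contains a separating transcendence basis. Hence for $E \subseteq K$ with $K/k(E)$ finite,
\begin{equation}\label{sep_basis}
\min_{u \in E^d} p^{v(u)}=[K:k(E)]_i.
\end{equation}

The function $v$ is the Lindstr\"om valuation of Bollen--Draisma--Pendavingh \cite{BDP}. It is a valuated matroid by \cite[Theorem 1]{Cartwright}, so it has the following exchange property by \cite[Theorem 2.3]{Murota}.

\begin{thm}\label{exchange}
Let $(x_i)_{i \in E}$ be a finite family in $K$, with repetitions allowed, and regard $v$ as a function on the $d$-element subsets of $E$. Suppose that $v(B)$ and $v(B')$ are finite, and let $I \subseteq B \setminus B'$. Then there is $I' \subseteq B' \setminus B$ with $|I'|=|I|$ and
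\[
v\big((B \setminus I) \cup I'\big)+v\big((B' \setminus I') \cup I\big) \leq v(B)+v(B').
\]
\end{thm}

Two tuples can always be indexed by disjoint sets. So any chosen entries of one transcendence basis can be exchanged with some entries of another, without increasing the sum of the two values of $v$.

\begin{lem}\label{replace}
Let $E \subseteq K$, $x \in k(E)$ and $u \in K^{d-1}$, with $v(x,u)<\infty$. Then $v(y,u) \leq v(x,u)$ for some $y \in E$.
\end{lem}

\begin{proof}
Choose a separating transcendence basis $w$ of $k(E,u)$ among the elements of $E$ and the entries of $u$. Exchanging $x$ with an entry $y$ of $w$ gives $v(y,u)+v(w') \leq v(x,u)+v(w)$. The entries of $w'$ lie in $k(E,u)$, so $v(w') \geq v(w)$. Hence $v(y,u) \leq v(x,u)$. As this is finite, $y$ is not an entry of $u$, and so $y \in E$.
\end{proof}

\subsection{Intersections counted without multiplicity}

Let $f \colon U \to X$ be a dominant rational self map, and let $\phi=f^* \colon K \to K$. For $0 \leq j \leq d$ put
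\begin{align*}
e_j(f)&=\min_{u \in K^d} v(\phi u_1,\dots,\phi u_j,u_{j+1},\dots,u_d),\\
\sigma_j(f)&=\#\big(f^{-1}L^j \cap L^{d-j}\big).
\end{align*}
Then $0=e_0 \leq e_j \leq e_d$ and $p^{e_d}=\deg_i f$. The number $\sigma_j(f)$ does not change if we shrink $U$. By Lemma \ref{replace}, the minimum defining $e_j(f)$ is attained with all $u_i$ in any given generating set of $K$. In particular $e_j(f)$, like $\sigma_j(f)$, is unchanged by extension of $k$.

\begin{prop}\label{multiplicity}
Every point of $f^{-1}L^j \cap L^{d-j}$ has multiplicity $p^{e_j(f)}$. Hence $\delta_j(f)=p^{e_j(f)}\sigma_j(f)$.
\end{prop}

\begin{proof}
Let $x_1,\dots,x_N$ be the coordinates of an affine chart meeting $X$. Start from a minimizing tuple $u$ whose entries are among the $x_i$. Adjoin to $k$ the entries of a generic $N \times N$ matrix, and pass to the algebraic closure. The rows of the matrix are linear forms in the $x_i$ which again generate the function field. By Lemma \ref{replace} we can replace $u_1$ by one of them and keep a minimizing tuple. We repeat this for $u_2,\dots,u_d$, with a new matrix each time. Thus the minimum is attained by independent generic linear forms $u_1,\dots,u_d$.

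The intersection $f^{-1}L^j \cap L^{d-j}$ avoids every proper closed subset of the closure of the graph which is defined over $k$. It is therefore a finite scheme of length $\delta_j(f)$, and it is the geometric generic fibre of the rational map $(\phi u_1,\dots,\phi u_j,u_{j+1},\dots,u_d)$ to $\A^d$. The length of this fibre at each point is the inseparable degree of the map, which is $p^{e_j(f)}$.
\end{proof}

The next estimate is a B\'ezout inequality without multiplicities. What matters is that the constant does not depend on $f$.

\begin{prop}\label{Bezout}
Let $k'/k$ be algebraically closed, and let $Y \subseteq X_{k'}$ be locally closed of pure dimension $j$. There is a constant $C$ such that
\[
\#\big(Y \cap f^{-1}L^j\big) \leq C\sigma_j(f)
\]
for every dominant rational self map $f$ of $X$.
\end{prop}

\begin{proof}
We may assume that $k'=k$ and that $Y$ is irreducible. In an affine chart meeting $Y$, choose polynomials $w_{j+1},\dots,w_d$ such that the closure of $Y$ is an irreducible component of their zero locus in $X$. Let $r \geq 1$ bound their degrees. The set $Z=Y \cap f^{-1}L^j$ is finite, lies in the chart, and avoids the other components of the zero locus. Assume that $Z \neq \emptyset$. Let $l_1,\dots,l_j$ be equations of $L^j$, and let $l_0$ be a linear form with no zero on $f(Z)$. The map
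\[
g=\big(\phi(l_1/l_0),\dots,\phi(l_j/l_0),w_{j+1},\dots,w_d\big)
\]
to $\A^d$ is defined near $Z$, and the points of $Z$ are isolated in $g^{-1}(0)$. So $g$ is quasi-finite and dominant on a neighbourhood of $Z$. Since $\A^d$ is normal, $\#Z$ is at most the separable degree of $g$ \cite[18.10.16]{EGA}.

The generic fibre of $g$ consists of isolated points of an intersection of $j$ divisors of class $H_2$ and $d-j$ divisors of class $rH_1$ on the closure of the graph. These classes are globally generated, so $\deg g \leq r^{d-j}\delta_j(f)$ \cite[Theorem 12.2]{Fulton}. The inseparable degree of $g$ is at least $p^{e_j(f)}$, by the definition of $e_j$. Proposition \ref{multiplicity} now gives $\#Z \leq r^{d-j}\sigma_j(f)$.
\end{proof}

\subsection{The Newton polygon}

In this subsection $p>1$. For $x \in K^j$ put $v(x)=\min_{y \in K^{d-j}}v(x,y)$. Thus $e_j(f)=\min_{x \in K^j}v(\phi x)$.

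\begin{lem}\label{convex}
\begin{enumerate}
\item For $x \in K^j$ one has $v(\phi x) \geq e_j(f)+v(x)$.
\item For $0<j<d$ one has $e_{j-1}(f)+e_{j+1}(f) \geq 2e_j(f)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $v(\phi x)=v(\phi x,y)<\infty$. Let $w$ be a separating transcendence basis of $K$. Exchange $\phi x$ with $j$ entries of $\phi w$. Writing $w=(w',w'')$ accordingly, we get
\[
v(\phi w',y)+v(\phi x,\phi w'') \leq v(\phi x,y)+v(\phi w).
\]
For $z \in K^d$ one has $v(\phi z)=e_d+v(z)$. So the left side is at least $e_j+e_d+v(x)$, and the right side equals $v(\phi x)+e_d$.

(2) Take a finite generating set $E$ of $K$, and consider the disjoint union of the families $\phi E$ and $E$. Call the members of the first one \emph{marked}. Then $e_j$ is the minimum of $v$ on the subsets with exactly $j$ marked elements. Choose minimizers $B$ for $e_{j+1}$ and $B'$ for $e_{j-1}$, with $|B \cap B'|$ as large as possible. Exchange a marked element of $B \setminus B'$ with an element $i'$ of $B' \setminus B$. If $i'$ were marked, the new set replacing $B$ would be a minimizer for $e_{j+1}$ having more elements in common with $B'$. So $i'$ is not marked, and both new sets have $j$ marked elements.
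\end{proof}

By (1), applied to iterates, $e_j(f^{m+n}) \geq e_j(f^m)+e_j(f^n)$. Also $e_j(f^n) \leq e_d(f^n)=ne_d(f)$. Hence the limits $\nu_j$ exist, and they form a convex sequence by (2). Proposition \ref{multiplicity} gives, in any characteristic,
\begin{equation}\label{sigma_limit}
\lim_n \sigma_j(f^n)^{1/n}=\lambda_j(f)/p^{\nu_j(f)}.
\end{equation}

To prove integrality we identify the Legendre transform of the polygon with a limit degree in the sense of difference algebra (compare \cite{Cohn,CH}).

\begin{lem}\label{limit_degree}
Let $a \geq 1$ be an integer and $q=p^a$. Let $M_n \subseteq K$ be the compositum of the fields $(\phi^iK)^{q^{n-i}}$, $0 \leq i \leq n$. Then for all large $n$,
\[
\log_p [M_{n+1}:M_n^q]=\max_{0 \leq j \leq d}\,(aj-\nu_j).
\]
\end{lem}

\begin{proof}
Put $r_n=\log_p[M_{n+1}:M_n^q]$, a non-negative integer. We have $M_{n+2}=M_{n+1}^q \cdot \phi(M_{n+1})$ and $\phi(M_n^q) \subseteq M_{n+1}^q$. Hence $r_{n+1} \leq r_n$, and $r_n$ is eventually equal to a constant $r$. Since $[M_n:M_n^q]=q^d$,
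\begin{equation}\label{first_rate}
\lim_n \tfrac1n \log_p[K:M_n]=ad-r.
\end{equation}

The extension $K/M_n$ is purely inseparable. So by (\ref{sep_basis}), $\log_p[K:M_n]$ is the minimum of
\begin{equation}\label{cost}
v(\phi^{n_1}u_1,\dots,\phi^{n_d}u_d)+a\sum_{i=1}^d(n-n_i)
\end{equation}
over $u \in K^d$ and $n=n_0 \geq n_1 \geq \dots \geq n_d \geq n_{d+1}=0$. Taking each $n_i$ equal to $n$ or $0$ shows that this minimum is at most $e_j(f^n)+a(d-j)n$ for every $j$.

For a lower bound put $t_j=n_j-n_{j+1}$ and $x^{(j)}=(\phi^{n_1-n_j}u_1,\dots,\phi^{n_j-n_j}u_j)$. Then $x^{(j+1)}=(\phi^{t_j}x^{(j)},u_{j+1})$, so Lemma \ref{convex}\,(1) gives $v(x^{(j+1)}) \geq e_j(f^{t_j})+v(x^{(j)})$. The tuple in (\ref{cost}) is $\phi^{t_d}x^{(d)}$. It follows that (\ref{cost}) is at least
\[
\sum_{j=0}^d \big(e_j(f^{t_j})+a(d-j)t_j\big).
\]
Here $\sum_j t_j=n$, and $e_j(f^t)=\nu_jt+o(n)$ uniformly for $0 \leq t \leq n$. So the limit in (\ref{first_rate}) equals $\min_j(\nu_j+a(d-j))$, which proves the lemma.
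\end{proof}

\begin{proof}[Proof of Theorem \ref{Newton}]
Only the integrality of the vertices remains. It is clear for $j=0$ and $j=d$. Suppose that $0<j<d$ and $s_j<s_{j+1}$. For every large integer $t$ there is an integer $a \geq 1$ with $s_j<a/t<s_{j+1}$. Apply Lemma \ref{limit_degree} to $f^t$, whose slopes are the $ts_i$. The maximum is attained at $j$, so $aj-t\nu_j \in \Z$. Two consecutive values of $t$ give $\nu_j \in \Z$.
\end{proof}

\section{Estimates for Betti numbers}

\subsection{Summary of results needed from sheaf theory}

We write $D(Y)=D^b_c(Y,\Ql)$. All functors are derived, and we ignore Tate twists. Complexes on locally closed subsets are extended by zero, and $\one_Z$ is the constant sheaf on $Z$. Euler characteristics $\chi$ are taken with compact support. If $Z \subseteq Y$ is closed, then each of $b(Y,A)$, $b(Z,A)$ and $b(Y \setminus Z,A)$ is at most the sum of the other two. In particular $b(Y,A) \leq \sum_{P \in \cP}b(P,A)$ for a stratification $\cP$ of $Y$.

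We use the following facts about the perverse $t$-structure \cite[Sections 2.2, 4.1, 4.2]{BBD}.
\begin{itemize}
\item If $g$ is affine, then $g_!$ is left $t$-exact and $g_*$ is right $t$-exact. If $g$ is quasi-finite, then $g_!$ is right $t$-exact.
\item If $g$ is smooth of relative dimension $n$, then $g^*[n]$ is $t$-exact.
\item If $i$ is a closed immersion defined locally by $m$ equations, then $i^*[-m]$ is left $t$-exact.
\item For a morphism $g \colon V \to \P^N$, the inclusion $i$ of $g^{-1}L^m$ satisfies $i^! \cong i^*[-2m]$ on $D(V)$, and $i^*[-m]$ is $t$-exact on $D(V)$.
\end{itemize}
The last fact holds because $g^{-1}L^m$ is the geometric generic fibre, over the Grassmannian, of an incidence scheme which is smooth over $V$.

For $A \in D(\P^e)$ put
\[
c_m(A)=\max_{j \geq m}\, b(L^j,A).
\]
These numbers are non-increasing in $m$, and vanish when $m$ exceeds the dimension of the support. They are invariant under $GL_{e+1}$ and under extension of $k$, and $c_m(A|_{L^j})=c_{m+j}(A)$. The number $c_0(A)$ is Sawin's complexity.

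\begin{thm}[\cite{QST}]\label{Sawin}
There is a constant $C_e$ such that the following hold for $A,B \in D(\P^e)$ and $m \geq 0$.
\begin{enumerate}
\item $c_m(A \otimes B) \leq C_e\,c_m(A)\,c_m(B)$.
\item $\sum_i c_m(\pH^iA) \leq C_e\,c_m(A)$.
\item Let $cc(A) \in CH_e(\overline{T^*\P^e}) \cong \Z^{e+1}$ be the class of the closure of Saito's characteristic cycle \cite{Saito} in the projective completion of the cotangent bundle. For generic $\gamma \in GL_{e+1}$,
\[
\chi(\P^e,A \otimes \gamma^*B)=(-1)^e\,cc(A) \cdot cc(B).
\]
\end{enumerate}
\end{thm}

For $m=0$, parts (1) and (2) are Theorems 5.2 and 6.15 of \cite{QST}. The general case follows by restriction to $L^m$. For (3) see Theorems 2.2 and 4.1 of \cite{QST}. We use (3) in the following form.

\begin{cor}\label{kinematic}
Let $0 \leq m \leq e$, and let $A \in D(\P^e)$ have support of dimension at most $e-m$. There are numbers $a_m,\dots,a_e$, determined by the $\chi(L^i,A)$, with $a_m=\chi(L^{e-m},A)$, such that for all $B \in D(\P^e)$ and generic $\gamma$,
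\[
\chi(\P^e,A \otimes \gamma^*B)=\sum_{j \geq m}a_j\,\chi(L^j,B).
\]
\end{cor}

\begin{proof}
Let $\Lambda^j$ be a linear subspace of codimension $j$. By Theorem \ref{Sawin}\,(3), the Gram matrix of the classes $cc(\one_{\Lambda^j})$ has entries $(-1)^e\max(e-i-j+1,0)$, and is invertible. So $cc(A)=\sum_{j=0}^e a_j\,cc(\one_{\Lambda^j})$, which gives the formula with the sum taken over all $j$. For $B=\one_{\Lambda^{e-i}}$ it reads
\[
\chi(L^{e-i},A)=\sum_{j \leq i}(i-j+1)a_j.
\]
These equations determine the $a_j$. Their left sides vanish for $i<m$, whence $a_j=0$ for $j<m$ and $a_m=\chi(L^{e-m},A)$.
\end{proof}

\subsection{An upper estimate}

The use of hyperplane sections and generic translates in the next proof follows \cite{Katz,QST}. The new point is to isolate the leading coefficient.

\begin{lem}\label{core}
Let $V$ be an affine scheme of finite type over $k$, let $\pi \colon V \to \P^e$ be \'etale, and let $g \colon V \to \P^N$ be any morphism. Let $m \geq 0$, and put
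\[
W=g^{-1}L^m, \qquad \sigma=\#\big(W \cap \pi^{-1}L^{e-m}\big),
\]
with $\sigma=0$ if $m>e$. There is a constant $C'$ such that, for every algebraically closed $k'/k$ and every $B \in D(\P^e_{k'})$,
\[
b(W,\pi^*B) \leq C_e\,\sigma\,c_m(B)+C'c_{m+1}(B).
\]
Here $L^m$ is generic over $k'$.
\end{lem}

\begin{proof}
We use induction on $e$. If $m>e$ then $W$ is empty, and the case $e=0$ is trivial. So let $e \geq 1$ and $m \leq e$. By Theorem \ref{Sawin}\,(2) it suffices to prove the inequality for perverse $B$, with $1$ in place of $C_e$. The complex $E=\pi^*B|_W[-m]$ is then perverse. As $W$ is affine, $H^i_c(W,E)=0$ for $i<0$.

\emph{Positive degrees.} The complex $Q=\pi_!E$ lies in $\pD^{\leq 0}(\P^e)$, so $H^i(\P^e \setminus L^1,Q)=0$ for $i>0$. Hence the Gysin map $H^{i-2}(L^1,Q) \to H^i(\P^e,Q)=H^i_c(W,E)$ is onto for $i>0$. Apply the induction hypothesis to $\pi^{-1}L^1 \to L^1$ and to $B|_{L^1}$. This map is defined over the algebraic closure of $k(L^1)$, so the resulting constant $C''$ does not depend on $k'$ or $B$. We obtain
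\begin{equation}\label{higher}
\sum_{i>0}\dim H^i_c(W,E) \leq b(W \cap \pi^{-1}L^1,\pi^*B) \leq C''c_m(B|_{L^1})=C''c_{m+1}(B).
\end{equation}

\emph{Semicontinuity in degree zero.} Let $G=GL_{e+1}$, taken over an algebraically closed field of definition of $B$ and $W$, and let $n=\dim G$. The map $\alpha \colon G \times V \to \P^e$, $(\gamma,x) \mapsto \gamma\pi(x)$, is smooth of relative dimension $n$. The subscheme $G \times W$ is defined locally by $m$ equations, and its projection $\mathrm{pr}$ to $G$ is affine. Therefore
\[
R=\mathrm{pr}_!\big(\alpha^*B|_{G \times W}\big)[-m] \qquad \text{satisfies} \qquad R[n] \in \pD^{\geq 0}(G).
\]
In particular $R$ is concentrated in degrees $\geq 0$. The stalk of $\cH^0R$ at $\gamma$ is $H^0_c(W,E_\gamma)$, where $E_\gamma=\pi^*\gamma^*B|_W[-m]$.

Let $j \colon G^\circ \to G$ be a dense open subset on which $\cH^0R$ is lisse, and let $i$ be the inclusion of its complement. The complement has dimension less than $n$, so $i^!R$ is concentrated in degrees $\geq 1$. Hence $\cH^0R$ injects into the underived direct image under $j$ of $j^*\cH^0R$. Since $G$ is normal, the stalks of this direct image have dimension at most its generic rank. Thus for generic $\gamma$,
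\begin{equation}\label{semicont}
\dim H^0_c(W,E) \leq \dim H^0_c(W,E_\gamma).
\end{equation}

\emph{The Euler characteristic.} The subspace $L^m$ is also generic over $k'(\gamma)$, and $c_{m+1}(\gamma^*B)=c_{m+1}(B)$. So $E_\gamma$ has no cohomology with compact support in negative degrees, and it satisfies (\ref{higher}). Hence
\begin{equation}\label{Euler}
\dim H^0_c(W,E_\gamma) \leq |\chi(\P^e,\pi_!\one_W \otimes \gamma^*B)|+C''c_{m+1}(B).
\end{equation}
Apply Corollary \ref{kinematic} to $A=\pi_!\one_W$. The numbers $\chi(L^i,A)=\chi(W \cap \pi^{-1}L^i)$ do not depend on $k'$ or $B$, and $a_m=\sigma$. So the first term on the right of (\ref{Euler}) is at most
\[
\sigma\,c_m(B)+\Big(\sum_{j>m}|a_j|\Big)c_{m+1}(B).
\]
Together with (\ref{higher}) and (\ref{semicont}) this proves the lemma.
\end{proof}

\begin{prop}\label{triangular}
There is a constant $C_X$, depending only on $X \subseteq \P^N$ and $\ell$, with the following property. Let $f \colon U \to X$ be a dominant rational self map and let $\cP$ be a stratification of $U$. Then there is a constant $C'$ such that for all $A \in D(X)$ and $0 \leq m \leq d$,
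\[
\sum_{P \in \cP}b(P \cap f^{-1}L^m,A) \leq C_X\,\sigma_m(f)\,c_m(A)+C'c_{m+1}(A).
\]
\end{prop}

\begin{proof}
In this proof $C$ denotes constants independent of $f$, $\cP$ and $A$. By Noetherian induction, fix a stratification of $X$ whose strata $S$ are as follows. Each $S$ is irreducible, of dimension $e$ say, and is closed in an affine open subset $O \subseteq \P^N$. Moreover there is a morphism $\tilde\pi \colon O \to \A^e \subseteq \P^e$ whose restriction $\pi$ to $S$ is \'etale. Write $W=f^{-1}L^m$.

\emph{Reduction to an affine open subset of a stratum.} Choose closed subsets $U=Z_d \supseteq \dots \supseteq Z_{-1}=\emptyset$ of $U$, with $\dim Z_i \leq i$, such that each $P \in \cP$ meets $Z_i \setminus Z_{i-1}$ in an open and closed subset. Then
\[
\sum_{P \in \cP}b(P \cap W,A) \leq \sum_{i=0}^d b\big((Z_i \setminus Z_{i-1}) \cap W,A\big) \leq 2\sum_{i=-1}^{d}\sum_S b\big(S \cap (U \setminus Z_i) \cap W,A\big).
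\]
Any open subset of $S$ is a union of $e+1$ affine open subsets. By the Mayer--Vietoris spectral sequence, the right side is therefore bounded by a sum of at most $C$ terms $b(V \cap W,A)$, where $V$ is an affine open subset of some $S \cap U$. It suffices to estimate one such term. We may assume that $m \leq e$, since otherwise $V \cap W$ is empty.

\emph{Passage to $\P^e$.} Let $B=\pi_!(A|_S) \in D(\P^e)$. Apply Lemma \ref{core} to the open immersion $O \to \P^N$ and the morphism $\tilde\pi$, and then apply Theorem \ref{Sawin}\,(1). For every $j$ we get
\[
b(L^j,B)=b(\tilde\pi^{-1}L^j,A \otimes \one_S) \leq C\,c_j(A \otimes \one_S) \leq C\,c_j(A).
\]
Hence $c_j(B) \leq C\,c_j(A)$ for every $j$. The diagonal of $S \times_{\P^e}S$ is open and closed, so $A|_S$ is a direct summand of $\pi^*B$. Lemma \ref{core}, applied now to $\pi|_V$ and $f|_V$, gives
\[
b(V \cap W,A) \leq C\,\sigma\,c_m(A)+C'c_{m+1}(A), \qquad \sigma \leq \#\big(Y \cap f^{-1}L^m\big),
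\]
where $Y=\pi^{-1}L^{e-m} \subseteq S$. The scheme $Y$ has pure dimension $m$ and does not depend on $f$. So $\sigma \leq C\sigma_m(f)$ by Proposition \ref{Bezout}.
\end{proof}

\subsection{A lower estimate}

Recall the stratification $\cA$ of $\P^N$ from Theorem \ref{main}. It is defined over the prime field.

\begin{prop}\label{test}
For every $A \in D(\P^N)$ and $0 \leq m \leq N$,
\[
b(L^m,A) \leq 3^{N(N+1)}\sum_{P \in \cA}b(P,A).
\]
\end{prop}

\begin{proof}
Let $Y=\A^1 \setminus \{0,1\}$. We claim that for $R \in D(Y^M)$, the total dimension of the geometric generic stalk of $R$ is at most $b(Y^M,R)$.

Suppose first that $M=1$. A perverse sheaf on $Y$ has cohomology with compact support only in degrees $0$ and $1$. So the perverse spectral sequence degenerates, and $b(Y,R)=\sum_i b(Y,\pH^iR)$. Since $\chi(Y)=-1$, the Grothendieck--Ogg--Shafarevich formula shows that the Euler characteristic of a perverse sheaf on $Y$ is at least its generic rank. This proves the claim for $M=1$. In general we apply this case to the direct image with compact support of $R$ under the first projection, and use induction on the geometric generic fibre.

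Now let $M=m(N+1)$, and view $\A^M$ as the space of $m \times (N+1)$ matrices. Let
\[
I=\{(x,a) \in \P^N \times \A^M : ax=0\},
\]
with projections $\mathrm{pr}_1$ and $\mathrm{pr}_2$, and let $R=\mathrm{pr}_{2!}\mathrm{pr}_1^*A$. The generic stalk of $R$ is $R\Gamma(L^m,A)$. Let $F$ run through the $3^M$ products of copies of $\A^1$, $\{0\}$ and $\{1\}$, and put $I_F=\mathrm{pr}_2^{-1}F$. By the claim and excision,
\[
b(L^m,A) \leq b(Y^M,R) \leq \sum_F b(F,R) \leq \sum_F\sum_{P \in \cA}b(I_F \cap \mathrm{pr}_1^{-1}P,\mathrm{pr}_1^*A).
\]
On $F$, each row of $a$ gives an equation $\sum_{i \in J}x_i+\sum_{i \in J'}a_ix_i=0$ in its own free entries $a_i$. Fix $P \in \cA$. If some $x_i$ with $i \in J'$ is non-zero on $P$, we can solve for $a_i$. Otherwise the equation holds on all of $P$ or nowhere on $P$. So $I_F \cap \mathrm{pr}_1^{-1}P$ is either empty or the product of $P$ with an affine space. The corresponding term is therefore $0$ or $b(P,A)$.
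\end{proof}

\section{\'Etale entropy}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\tau=\max_j \lambda_j/p^{\nu_j}$. By (\ref{sigma_limit}),
\begin{equation}\label{tau}
\tau=\lim_n\ \max_j \sigma_j(f^n)^{1/n}.
\end{equation}
The sequence $\mu_j/p^{s_j}$ is non-increasing, and its partial products are the numbers $\lambda_j/p^{\nu_j}$. Hence $\log\tau=\sum_j\log^+(\mu_j/p^{s_j})$.

\emph{The upper bound.} Fix a stratification $\cP$ of $X$, and define $T \colon D(X) \to D(X)$ by $TA=\bigoplus_{P \in \cP}f_!(A|_{P \cap U})$. Base change gives
\[
T^nA=\bigoplus_{P \in \cP_n}f^n_!(A|_P), \qquad b(L^m,T^nA)=\sum_{P \in \cP_n}b(P \cap f^{-n}L^m,A).
\]
Fix $r \geq 1$, and apply Proposition \ref{triangular} to $f^r \colon U_r \to X$ and $\cP_r$. We find a constant $C_r$ such that for all $A \in D(X)$ and $0 \leq m \leq d$,
\[
c_m(T^rA) \leq C_X\,\sigma_m(f^r)\,c_m(A)+C_r\,c_{m+1}(A).
\]
Also $c_{d+1}(A)=0$. So the effect of $T^r$ on the vector $(c_0,\dots,c_d)$ is bounded by a fixed non-negative triangular matrix, with diagonal entries $C_X\sigma_m(f^r)$. We iterate this bound, starting from each of $A,TA,\dots,T^{r-1}A$, and obtain
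\[
\limsup_n c_0(T^nA)^{1/n} \leq \big(C_X\max_m\sigma_m(f^r)\big)^{1/r}.
\]
The constant $C_X$ does not depend on $r$. Letting $r \to \infty$ and using (\ref{tau}), we get
\begin{equation}\label{upper}
\limsup_n \Big(\sum_{P \in \cP_n}b(P,A)\Big)^{1/n} \leq \limsup_n c_0(T^nA)^{1/n} \leq \tau.
\end{equation}
For $A=\one_X$ this gives $\het(f) \leq \log\tau$. For $\cP=\{X\}$, the projection formula and Theorem \ref{Sawin}\,(1) give
\[
b(U_n,A \otimes f^{n*}B)=b(X,T^nA \otimes B) \leq C_N\,c_0(T^nA)\,c_0(B).
\]
So the growth rate in (2) is also at most $\log\tau$.

\emph{The lower bound.} Let $\cP$ refine $\cA|_X$, let $V \subseteq U_n$ be a dense open subset, and put $C=3^{N(N+1)}$. We apply Proposition \ref{test} twice. The first application is to the constant sheaf on $V \cap f^{-n}L^j$, over the field of definition of $L^j$. The second is to the complexes $f^n_!\one_{V \cap P}$. This gives
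\begin{align*}
\sigma_j(f^n)=b(L^{d-j} \cap V \cap f^{-n}L^j)
&\leq C\sum_{P \in \cP}b(P \cap V \cap f^{-n}L^j)\\
&=C\sum_{P \in \cP}b(L^j,f^n_!\one_{V \cap P})\\
&\leq C^2\sum_{P,P' \in \cP}b(V \cap P \cap f^{-n}P').
\end{align*}
For $V=U_{n+1}$, the sets in the last sum are disjoint and are stratified by members of $\cP_{n+1}$. So the sum is at most $\sum_{P \in \cP_{n+1}}b(P)$. With (\ref{tau}) and (\ref{upper}) this proves (\ref{formula}) and (1). For $V=U_n$, the last sum equals $b(U_n,A \otimes f^{n*}A)$ with $A=\bigoplus_{P \in \cP}\one_P$. This completes the proof of (2).

\emph{Irreducible components.} Let $\cP$ be arbitrary. An $m$-dimensional irreducible component of $P \in \cP_n$ meets $L^m$ in a non-empty finite set, which avoids the other components. The points of this set are isolated in $P \cap L^m$, so they contribute to $H^0_c$. Hence $P$ has at most $\sum_{m=0}^d b(P,\one_{X \cap L^m})$ components. All the strata are defined over $k$, so the same subspaces $L^m$ serve for every $n$. Apply (\ref{upper}) over their field of definition. It shows that the total number of components grows at rate at most $\tau$.

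Conversely, let $k$ be uncountable, and choose $j$ with $\lambda_j/p^{\nu_j}=\tau$. We can find $L^j$ and $L^{d-j}$, defined over $k$, which are generic over a countable field of definition of $X$, $U$ and $f$. Choose $\cP$ so that $X \cap L^j$ and $X \cap L^{d-j}$ are unions of strata. Then $U_{n+1} \cap L^{d-j} \cap f^{-n}L^j$ is a union of members of $\cP_{n+1}$, and it consists of $\sigma_j(f^n)$ points. This proves (3).
\end{proof}

\begin{cor}\label{stable}
For every dominant rational self map, $\het(f \times \mathrm{id}_X)=\log\lambda(f)$.
\end{cor}

\begin{proof}
Put $g=f \times \mathrm{id}_X$, and use the Segre embedding. Then $\delta_j(g^n)$ is a linear combination of the $\delta_i(f^n)$ with $j-d \leq i \leq j$, whose coefficients are positive and independent of $n$. So $\lambda_j(g) \leq \lambda(f)$, with equality for $j=d$. A separating transcendence basis of the second factor is fixed by $g^*$, and it extends to one of $X \times X$. Hence $e_d(g^n)=0$ for all $n$, and (\ref{formula}) gives the result.
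\end{proof}

\begin{proof}[Proof of Corollary \ref{GY_k}]
If $f$ is separable then all $\nu_j$ vanish, so $\het(f)=\log\lambda(f)$. Now apply Theorem \ref{known}\,(1), Theorem \ref{GY} and Corollary \ref{stable}.
\end{proof}

\begin{cor}\label{periodic}
Let $f$ be a dominant rational self map, and let $\mathrm{Fix}(f^n)=\{x \in U_n : f^n(x)=x\}$. Then
\[
\limsup_n\, b(\mathrm{Fix}(f^n))^{1/n} \leq \lambda(f).
\]
\end{cor}

\begin{proof}
Apply Theorem \ref{main}\,(2) to $f \times \mathrm{id}_X$, taking for $A$ and $B$ the constant sheaf on the diagonal, and use Corollary \ref{stable}.
\end{proof}

Over $\C$, Dinh--Nguyen--Truong \cite{DNT} proved this bound for the number of isolated periodic points, counted with multiplicity. Corollary \ref{periodic} ignores multiplicities, but it holds in every characteristic and also controls the components of positive dimension.

\section{Entropy and the Frobenius}\label{Frobenius}

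In this section $p>1$. We begin with some computations.

\begin{ex}\label{examples}
\begin{enumerate}
\item Let $f$ be the Frobenius of a variety defined over $\F_q$, $q=p^a$. Then $\phi K=K^q$, so $e_j(f^n)=ajn$. Thus $\mu_j=p^{s_j}=q$ for all $j$, and $\het(f)=0$.
\item The self maps $x \mapsto x^p$ and $x \mapsto x^p+x$ of $\P^1$ have entropies $0$ and $\log p$. They act in the same way on cohomology, so this action does not determine the Newton polygon.
\item Let $f$ be the monomial map given by a non-singular integer matrix $M$. The $\mu_j$ are the complex absolute values of the eigenvalues of $M$ \cite{FW,Lin}. On a tuple of monomials, $v$ is the $p$-adic valuation of the determinant of the exponents. By Lemma \ref{replace}, $e_j(f^n)$ is therefore the least valuation of a $j \times j$ minor of $M^n$. So the $s_j$ are the $p$-adic valuations of the eigenvalues of $M$. For instance the homeomorphism $(x,y) \mapsto (x,y^p)$ has slopes $0,1$ and entropy $\log p$.
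\end{enumerate}
\end{ex}

Yomdin's half of Theorem \ref{GY} bounds the eigenvalues on cohomology by the entropy. In characteristic $p$ it takes the following form.

\begin{cor}\label{Weil}
Let $f$ be a surjective self map of a smooth projective variety of dimension $d$. Every complex eigenvalue $\alpha$ of $f^*$ on $H^m(X,\Q_\ell)$ satisfies
\[
|\alpha| \leq e^{\het(f)}\,(\deg_i f)^{m/2d}.
\]
\end{cor}

\begin{proof}
By convexity $\nu_j \leq j\nu_d/d$. So (\ref{formula}) gives $\lambda_j \leq e^{\het(f)}(\deg_if)^{j/d}$. Now apply Theorem \ref{known}\,(2).
\end{proof}

For separable maps this is Yomdin's inequality. For the Frobenius it is Deligne's bound $|\alpha| \leq q^{m/2}$, on which Theorem \ref{known} depends. We finish by showing that a polarized map has entropy zero only if it comes from a Frobenius.

\begin{prop}\label{zero_entropy}
Let $f$ be a self map of a normal projective variety $X$ of dimension $d \geq 1$. Suppose that $f^*\mathcal{L} \cong \mathcal{L}^{q}$ for an ample line bundle $\mathcal{L}$ and an integer $q \geq 2$. The following are equivalent.
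\begin{enumerate}
\item $\het(f)=0$.
\item The integer $q$ is a power of $p$, and there are a variety $X'_0$ over $\F_q$ and a finite universal homeomorphism $X'_0 \otimes k \to X$ under which $f$ lifts to the Frobenius.
\end{enumerate}
\end{prop}

\begin{proof}
Universal homeomorphisms preserve stratifications and Betti numbers. So (2) implies (1), by Example \ref{examples}\,(1).

Assume (1). The map $f$ is finite of degree $q^d$, and $\mu_j=q$ for all $j$. By (\ref{formula}), $p^{s_j} \geq q$ for all $j$. But $\prod_j p^{s_j}=\deg_if \leq q^d$. So $f$ is purely inseparable, and $p^{s_j}=q$ for all $j$. As the slopes are rational, $q=p^a$ for an integer $a$, and $\nu_j=aj$.

Lemma \ref{limit_degree} now gives $M_{n+1}=M_n^q$ for some $n$, and hence $\phi M_n \subseteq M_n^q$. Both fields have index $q^d$ in $M_n$, so they are equal. Extend $\phi$ to the perfect closure of $K$, and put $K'=M_n^{1/q^n}$. This is a finite purely inseparable extension of $K$, and $\phi K'=K'^q$. Let $X'$ be the normalization of $X$ in $K'$. Then $X' \to X$ is a finite universal homeomorphism, and $f$ lifts to a finite map $f' \colon X' \to X'$.

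Both $f'$ and the absolute $q$-th power map $F$ of $X'$ are finite homeomorphisms onto a normal scheme, and they correspond to the same subfield of $K'$. Hence $f'=\theta \circ F=F \circ \theta$ for an automorphism $\theta$ of the scheme $X'$, which acts on $k$ by $c \mapsto c^{1/q}$. On $X'$ we have $\theta^*\mathcal{L}^q \cong f'^*\mathcal{L} \cong \mathcal{L}^q$. So $\theta$ induces a semilinear automorphism of the graded ring $R=\bigoplus_m H^0(X',\mathcal{L}^{qm})$. By Lang's theorem, applied in each degree, $R=R^\theta \otimes_{\F_q}k$. Put $X'_0=\mathrm{Proj}\,R^\theta$. Since $\theta$ fixes the functions on $X'_0$, the map $f'^*$ raises them to the $q$-th power. Thus $f'$ is the Frobenius of $X'=X'_0 \otimes k$.
\end{proof}

\end{document}
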